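# Superrigid Kleinian groups: Counterexamples to Platonov's conjecture in real rank one

Claude

*Autonomous unpublished manuscript*

**Abstract**

Bass and Lubotzky found nonarithmetic superrigid groups in a product of two rank one groups. We find them in a single one, the real hyperbolic group $\mathrm O(n,1)$. For all large $n$ we construct a finitely generated, discrete, Zariski dense subgroup of infinite covolume which has the same profinite completion, and the same representations, as an $S$-arithmetic group of higher rank.

## 1. Platonov's conjecture and Kleinian groups

(1.1) *Rigid groups.* We use the terminology of [BL]. Representations are finite dimensional and complex. A finitely generated group is *representation rigid* if it has finitely many irreducible representations in each dimension. It is *representation superrigid* if the Zariski closures of its linear images have bounded dimension, and *representation reductive* if all its representations are semisimple. It is of *arithmetic type* if it is abstractly commensurable with a product of $S$-arithmetic groups over number fields.

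Platonov [PR, p. 437] conjectured that a rigid linear group is of arithmetic type. The counterexamples of Bass and Lubotzky [BL] are fiber products in $\Gamma\times\Gamma$, where $\Gamma$ is a lattice in $F_{4(-20)}$. Lubotzky [Lu] extended the method to $\mathrm{Sp}(n,1)$. These groups project onto an arithmetic lattice in each simple factor, and they owe their rigidity to that lattice.

This leaves the question whether superrigidity forces a discrete Zariski dense subgroup of one rank one group to be a lattice. We show that it does not, even in $\mathrm O(n,1)$, whose lattices do not satisfy Margulis superrigidity in general. Write $\mathrm O^+(n,1)$ for the subgroup preserving each half of the light cone.

(1.2) THEOREM. *There are integers $N$ and $n_0$ such that, for every $n\ge n_0$, the group $\Gamma=\mathrm O^+(n,1;\mathbb Z[1/N])$ has a finitely generated subgroup $\Lambda$ with the following properties.*

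(a) *$\Lambda$ is a discrete, Zariski dense subgroup of $\mathrm O(n,1)$ of infinite covolume.*

(b) *The inclusion induces an isomorphism $\hat\Lambda\to\hat\Gamma$ of profinite completions.*

(c) *Every representation of $\Lambda$ extends uniquely to $\Gamma$. The group $\Lambda$ is representation rigid, reductive and superrigid, and its finite index subgroups have finite abelianization.*

(d) *$\Lambda$ is not of arithmetic type.*

Passing to a torsion-free subgroup of finite index gives:

(1.3) COROLLARY. *In every large dimension there is a complete real hyperbolic manifold of infinite volume whose fundamental group is finitely generated, Zariski dense and representation superrigid. All its finite covers have first Betti number zero.*

In dimensions two and three, by contrast, every finitely generated nonelementary Kleinian group has a finite index subgroup with infinite abelianization. The last case of this is Agol's theorem [Ag].

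We do not claim that $\Lambda$ is finitely presented or convex cocompact, and we have not estimated $n_0$.

(1.4) *Earlier work.* One way to look for superrigid nonlattices is to enlarge a higher rank lattice. Chatterji and Venkataramana [CV] showed that in many cases the result is again a lattice. Danciger, Guéritaud and Kassel [DGK] obtained nonlattices in this way, but theirs are free products and so are not rigid. A discrete subgroup of $\mathrm O(n,1)$ contains no higher rank lattice and no infinite Kazhdan group. The rigidity of $\Lambda$ therefore cannot be inherited from such a subgroup. To our knowledge, (1.2) gives the first superrigid discrete Zariski dense nonlattices in a simple group of real rank one.

We borrow several ideas. The use of quotients with no finite quotients is due to Platonov and Tavgen [PT]. Bridson and Grunewald [BG] combined it with the construction of Rips [Ri]. Section 3 uses Wise's polygonal form of that construction [Wi], and a representation modeled on those of Bourdon [Bo], Kapovich [Ka] and Haglund–Wise [HW]. Section 7 is a combination argument in the spirit of Baker–Cooper [BC].

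(1.5) *The method.* The group $\Gamma$ is not discrete in $\mathrm O(n,1)$. We present it using conjugates of one convex cocompact group $\Delta$, glued along free subgroups, together with a subgroup $\Phi$ of a compact group that centralizes $\Delta$ (Sections 3–5). The group $\Phi$ lets us put all the relators in general position.

We then replace $\Delta$ and $\Phi\times\Delta$ by much smaller subgroups with the same profinite completions, and slide the relators far apart along the free subgroups (Section 6). Finite quotients do not detect these changes. In hyperbolic space, however, any ball of a fixed large radius in the resulting complex meets at most one relator. This gives discreteness (Section 7).

(1.6) *Conventions.* We write $U\ominus U'$ for the orthogonal complement of $U'$ in $U$, and $\partial U$ for the set of real isotropic lines in $U$. If $U$ contains a negative vector, $\mathbb H(U)$ is its hyperbolic space. The limit set of a group $G$ is $\mathcal L(G)$.

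We use the Morse lemma and the *local-to-global principle* [CDP, Ch. 3]. The latter says that, given quasigeodesic constants, there is an $R$ such that a path is a uniform quasigeodesic as soon as its subpaths of length at most $R$ are quasigeodesics with the given constants. All constants are independent of the dimension.

## 2. Profinite completions and a universal quotient

We begin with three known results.

(2.1) THEOREM (Grothendieck [Gr]). *If a homomorphism $\Lambda\to\Gamma$ of finitely generated groups induces an isomorphism of profinite completions, then over any field restriction is an equivalence between their categories of finite dimensional representations.*

(2.2) LEMMA ([BG]; cf. [BL, (6.7)]). *Let $1\to K\to\Delta\to Q\to1$ be an exact sequence of finitely generated groups, with $\hat Q=1$ and $H_2(Q,\mathbb Z)=0$. Then $\hat K\to\hat\Delta$ is an isomorphism.*

(2.3) THEOREM (Bridson [Br]). *There is a finitely presented acyclic group $Q$, with $\hat Q=1$, that contains every finitely presented group.*

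We fix this $Q$. By Higman's theorem [Hi] it contains every countable recursively presented group. We need a free subgroup of $Q$ whose subgroups can be enlarged at will.

(2.4) PROPOSITION. *A finitely generated free group $F$ has an embedding in $Q$ with the following property. Suppose given:*

- *a finitely presented group $\Psi$;*
- *a subgroup $C\le F$ with a recursively enumerated free basis;*
- *a homomorphism $\theta:C\to\Psi$, given recursively on that basis;*
- *a finite set $\Omega\subset Q$.*

*Then there is a finitely generated $P$, with $C\le P\le Q$, such that $\theta$ extends to an epimorphism $P\to\Psi$ inducing an isomorphism $\hat P\to\hat\Psi$, and*
$$P\cap F\omega F\subset C\qquad(\omega\in\Omega).$$

*Proof.* Fix some embedding $\iota:F\to Q$. List, each infinitely often, all pairs consisting of a finite presentation of a group $\Psi$ and a program that enumerates pairs $(c,y)$, with $c\in F$ and $y$ a word in the generators of $\Psi$. Stop a program at its first output for which the elements $c$ produced so far fail to be a free basis of the group they generate. This is decidable.

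Each entry $e$ of the list now defines a subgroup $C_e\le F$ and a homomorphism $\theta_e:C_e\to\Psi_e$. Embed $C_e$ in $P_e=\Psi_e\times Q$ by $(\theta_e,\iota)$. Amalgamate all the $P_e$ with $F$ along the $C_e$. The resulting group $Q_0$ is recursively presented, so we may embed it in $Q$.

Now take the data of the proposition. The set $\Omega\cap Q_0$ lies in the subamalgam generated by $F$ and finitely many $P_e$. Choose an entry $e$ describing $(\Psi,C,\theta)$ that is not one of these, and put $P=P_e$. Then $P$ meets that subamalgam in $C$. If $\omega\notin Q_0$, then $F\omega F$ misses $Q_0$. Finally $\hat P=\hat\Psi$ since $\hat Q=1$. ∎

## 3. A Kleinian Rips construction

Let $\mathcal H$ be a set of forty indices, divided into twenty pairs $\{h,\bar h\}$. Give each pair a *type* $0,1,2$ or $3$, with five pairs of each type. Embed the free group
$$F=\mathop{\ast}_{h\in\mathcal H}\big(\langle a_h,b_h\rangle*\langle w_h\rangle\big)$$
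in $Q$ as in (2.4).

(3.1) PROPOSITION. *There exist:*

- *a rational quadratic space $V=T\perp E$, where $T=\mathbb Q^{2,1}$ and $E$ is positive definite with a given orthogonal basis;*
- *planes $T_j=\nu_j^\perp\subset T$ $(j=1,2,3)$ which bound three consecutive sides of a compact right-angled polygon in $\mathbb H(T)$;*
- *subspaces $E_h\subset E$ spanned by pairwise disjoint sets of basis vectors;*
- *a torsion-free convex cocompact group $\Delta\le\mathrm O^+(V)$ and an epimorphism $\psi:\Delta\to Q$ with finitely generated kernel $K$;*
- *nonabelian, free, convex cocompact subgroups $M_h\le\Delta$.*

*Put $T_0=T$. For $h$ of type $j$ put $B_h=T_j$ and $V_h=B_h+E_h$. Then:*

(i) *$\psi$ maps $M_h$ injectively into $\langle a_h,b_h\rangle$;*

(ii) *$M_h$ acts trivially on $V_h^\perp$;*

(iii) *$\mathcal L(\Delta)\cap\partial(T+E_h)=\mathcal L(M_h)$.*

The proof occupies (3.2)–(3.5).

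(3.2) *The presentation.* Choose a finite presentation of $Q$ by positive words. We require that the generators come in pairs $x,\bar x$, that each $x\bar x$ is a relator, and that there are generators representing $1$, $a_h$ and $b_h$. Let $p$ be twice the greatest relator length, plus $5$.

Take letters $\alpha_1,\dots,\alpha_r$, with $r$ large, and letters $y_{x,i},z_{x,i}$ for each generator $x$ and $1\le i\le r$. Take also *special* letters: one with value $1$, and for each $h$ three with values $1,a_h,b_h$. Let $G_0$ be the group on all these letters with relators
$$y_{x,i}\,\alpha_i\,z_{x,i}\,*,\qquad y_{x,i}\,z_{x,i}\,*,\qquad y_{x,i+1}\,z_{x,i}\,*\quad(i<r),$$
$$y_{x_1,\cdot}*y_{x_2,\cdot}*\cdots y_{x_l,\cdot}*\qquad\text{for each relator }x_1\cdots x_l\text{ of }Q,$$
$$m*z_{x,\cdot}*\qquad\text{for each special letter }m\text{ with value }x.$$
The dots are pairwise distinct indices. Each $*$ is a nonempty positive word in the $\alpha_i$, and every relator has length $p$.

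We arrange that no cyclic two-letter subword occurs twice among the relators. The prescribed two-letter subwords are distinct, and there are $O(r)$ places to fill. Fill them one at a time, always using a letter $\alpha_i$ that has occurred a bounded number of times. With a suitable bound, at least $r/2$ letters qualify. Only boundedly many of them would repeat a subword, so this succeeds for large $r$.

Put $K_0=\langle\alpha_1,\dots,\alpha_r\rangle$. The first row of relators gives
$$z_{x,i}\in y_{x,i}^{-1}K_0,\qquad y_{x,i+1}\in K_0y_{x,i},\qquad y_{x,i}\alpha_iy_{x,i}^{-1}\in K_0.$$
Hence $y_{x,1}K_0y_{x,1}^{-1}\subset K_0$. The relators coming from $x\bar x$ give the reverse inclusion. So $K_0$ is normal, and $G_0/K_0=Q$. Call the quotient map $\psi$. Since $\hat Q=1$, it maps every finite index subgroup of $G_0$ onto $Q$, with finitely generated kernel.

(3.3) *The square complex.* Let $Y$ be the $p$-fold cyclic cover of the presentation complex defined by word length. Its edges are colored by $\mathbb Z/p$, and the sides of each polygon have the colors $1,\dots,p$ in order. Vertex links are simple bipartite graphs. So the universal cover $X$ is CAT$(-1)$ when its polygons are made regular and right-angled, and $G=\pi_1Y$ is torsion-free and hyperbolic.

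Subdivide each polygon into $p$ squares. Then $X$ is a CAT(0) square complex. Give color $i$ to the wall dual to the segment joining the center of a polygon to its $i$-th side. Crossing walls have consecutive colors, and the two halves of an edge of $Y$ of color $j$ are dual to walls of colors $j-1$ and $j+1$. From now on paths are edge paths in the subdivision.

A connected subgraph dual only to walls of colors $i$ and $i+1$ lies within distance $2$ of a single polygon vertex. Hence:

(1) Among the walls crossed by a geodesic of length $5$, there are two whose colors are distinct and not consecutive.

Let $v_0\in X$ be a polygon vertex between colors $1$ and $2$. Let $\varepsilon$ be the lift of color $2$ of the first special letter that starts at $v_0$, and let $v_1$ be its other end.

For $h$ of type $j$, take the lifts to $Y$ of its three special letters, of color $j$ (of color $1$ if $j=0$). They form a theta graph. Let $X_h$ be the component of its preimage in $X$ that contains $v_0$, or $v_1$ if $j=3$. The stabilizer $G_h$ of $X_h$ is mapped by $\psi$ isomorphically onto $\langle a_h,b_h\rangle$.

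No two special letters are consecutive in a relator. So $\varepsilon$ and all the $X_h$ lie in one convex subtree of $X$. Each $X_h$ is therefore convex, and no wall crosses two of the sets $\varepsilon$, $X_h$ $(h\in\mathcal H)$.

By [Ag] and [HW], quasiconvex subgroups of $G$ are separable. By Minasyan [Mi], so is every translate of a finite product of them. This gives:

(2) Let $\mathcal S,\mathcal S'$ be disjoint sets of walls, each a finite union of orbits of a quasiconvex subgroup. Then some finite index normal subgroup of $G$ carries no wall of $\mathcal S$ to a wall of $\mathcal S'$.

Indeed, the set of elements carrying some wall of $\mathcal S$ into $\mathcal S'$ is a finite union of translates of such products, and it does not contain $1$.

(3.4) *The representation.* Choose rational normals $\nu_i\in T$ $(i\in\mathbb Z/p)$ to the sides of a compact right-angled $p$-gon. To obtain them, perturb $p-1$ sides of a regular one in turn, and close up with a common perpendicular. Put $T_i=\nu_i^\perp$, so that $T_i$ is spanned by $\nu_{i-1}$ and $\nu_{i+1}$. Let $\delta>0$ be the least distance between the lines of two nonconsecutive sides. Fix $o\in\mathbb H(T)$.

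Let $\Delta\lhd G$ have finite index. Call the $\Delta$-orbit of a wall its *label*. For each label $c$, of color $i$, take a vector $e_c$ with the same norm as $\nu_i$. These vectors are declared to be an orthogonal basis of $E$. Let $s_c$ be the reflection in $\nu_i-e_c$. As an exception, put $s_c=1$ for the two labels of the walls crossing $\varepsilon$.

The reflections attached to crossing walls commute. So the product of the $s_c$ along a path depends only on its endpoints. This defines a representation $\rho:\Delta\to\mathrm O^+(V)$ and an equivariant map $f$ from the vertices of $X$ to $\mathbb H(V)$, with $f(v_0)=o$. The Lipschitz constant of $f$ does not depend on $\Delta$.

Consider a geodesic of length $l$ whose labels $c_1,\dots,c_l$ are distinct. Let $U$ be spanned by $T$ and any vectors $e_c$ with $c$ not among these labels. We claim that
$$\operatorname{dist}\big(s_{c_1}\cdots s_{c_l}\,o,\ \mathbb H(U)\big)\ \ge\ \eta\,(l-15),\qquad \eta=\tfrac15\log\cosh(\delta/4).\tag{3}$$

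Apply the reflections to $o$ one at a time. A reflection of color $i$ replaces the $T$-component by its orthogonal projection to $T_i$. It also creates a component along a vector $e_c$, which the later reflections fix. In $\mathbb H(T)$ this projection moves the corresponding point to the nearest point of $\mathbb H(T_i)$, through some distance $d$, and it multiplies the length of the vector by $\cosh d$.

The hyperbolic cosine of the left side of (3) is thus the product of these factors. By (1), any five consecutive nonexceptional labels contribute a factor at least $\cosh(\delta/4)$. At most two labels are exceptional, and (3) follows.

(3.5) *The choice of $\Delta$.* Let $J_h$ be the set of labels of walls crossing $X_h$. Given $R_1$, we can by (2) choose $\Delta$ so that:

- every geodesic of length at most $R_1$ has distinct labels;
- the $J_h$ are pairwise disjoint and contain no exceptional label;
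- a wall within distance $R_1$ of $X_h$ that does not cross $X_h$ has its label outside $J_h$.

If $R_1$ is large, then (3) with $U=T$ and the local-to-global principle show that $f$ is a quasi-isometric embedding, with constants independent of $\Delta$. So $\rho$ is faithful and convex cocompact, and we identify $\Delta$ with its image. Put $M_h=G_h\cap\Delta$, and let $E_h$ be spanned by the $e_c$ with $c\in J_h$. Then (i) and (ii) are clear.

For (iii), let $\xi\in\mathcal L(\Delta)\setminus\mathcal L(M_h)$. Projecting to the convex subcomplex $X_h$, we find a geodesic ray from a vertex $v\in X_h$ to $\xi$ that crosses no wall of $X_h$. The product of reflections along a path from $v_0$ to $v$ preserves $U=T+E_h$. So the image of the ray starts in $\mathbb H(U)$.

If $\xi\in\partial U$, this image stays within a uniform distance of $\mathbb H(U)$, by the Morse lemma. But by (3), after $R_1$ steps it is at distance at least $\eta(R_1-15)$. For large $R_1$ this is a contradiction. This proves (3.1). ∎

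(3.6) COROLLARY. *If $h\ne h'$ and $\kappa\in K$, then $\mathcal L(M_h)\cap\kappa\mathcal L(M_{h'})=\emptyset$. Moreover $\mathcal L(\Delta)\cap\partial T=\emptyset$.*

*Proof.* By (i), $M_h\cap\kappa M_{h'}\kappa^{-1}=1$. Quasiconvex subgroups with trivial intersection have disjoint limit sets. The second assertion follows from the first and (iii). ∎

## 4. The arithmetic group

(4.1) *Notation.* Let $k=\dim V$ and $n\ge n_0=200k$. By the four squares theorem we can embed $V$ in $\mathbb Q^{n_0,1}\subset\mathbb Q^{n,1}$, together with a copy $U_h$ of $V\ominus V_h$ for each $h$, all mutually orthogonal. Let $\Delta$ act trivially on $V^\perp$.

Let $t_h$ be the involution that exchanges $V\ominus V_h$ with $U_h$ and fixes the orthogonal complement of their sum. It commutes with $M_h$. Put $\sigma_h=t_ht_{\bar h}$. Then
$$V\cap t_hV=V_h,\qquad \sigma_h\text{ fixes }B_h\text{ pointwise},\qquad \sigma_h(V\ominus B_h)\perp V.$$

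Let $\tau$ span $T_1\cap T_2$. Fix $h_0$ of type $3$. Since $\tau\notin T_3$, we have $\langle\tau,\sigma_{h_0}\tau\rangle=c\langle\tau,\tau\rangle$ for some rational $c>1$.

Fix orthogonal bases of $T$ adapted to each $T_j$, including the basis $(\tau,\nu_1,\nu_2)$. Put $A=\mathbb Z[1/N]$ and $L=A^{n+1}$. Choose $N$ even and so divisible that:

- $\Delta$ and the $t_h$ preserve $L$;
- the chosen basis vectors of $T$ and $E$ lie in $L$, and their norms are units of $A$;
- $c\in A$, and $c^2-1$ is a unit of $A$.

This does not depend on $n$. Let $\Gamma=\mathrm O^+(L)$. Write $Z(U)$ for the pointwise stabilizer in $\Gamma$ of a subspace $U$, and put $\Phi=Z(V)$. Then $\Phi\times\Delta\le\Gamma$. Both $\Gamma$ and $\Phi$ are finitely presented [BS].

We use strong approximation in the following form (cf. [PR, Ch. 7]). *For a nondegenerate rational quadratic form in at least five variables and a rational $b\ne0$, the rational vectors of norm $b$ are dense in the adelic ones, the $2$-adic component being omitted.*

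(4.2) LEMMA. (a) *Let $U$ be a rational subspace containing a negative vector, with $\dim U\le20k$, and let $b$ be a positive unit of $A$. Then the vectors of norm $b$ in $L\cap U^\perp$ are dense in the real sphere of that norm in $U^\perp$.*

(b) *Suppose moreover that $\dim U\le 3k$. Let $(m_i)$ and $(m_i')$ be orthogonal families of at most $3k$ vectors in $L\cap U^\perp$, with the same unit norms. Then some element of $Z(U)$ takes each $m_i$ to $m_i'$.*

*Proof.* (a) At a prime $q\nmid N$, the reduction of $L\cap U^\perp$ has a nondegenerate subspace of dimension at least $n+1-40k$. So $b$ is represented over $\mathbb Z_q$. At the other places it is represented over the local field. Apply strong approximation.

(b) By (a), choose a third such family $(m_i'')$ orthogonal to $U$ and to both. The reflections in $m_i-m_i''$ and $m_i'-m_i''$ preserve $L$, since their roots have unit norm. A suitable product of them does what is required. ∎

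(4.3) LEMMA. *Let $U=B\perp B'$ have dimension at most $k$. Suppose that $B$ contains a negative vector and that $B'$ has an orthogonal basis in $L$ with unit norms. If $\sigma\in Z(B)$ and $\sigma B'\perp U$, then $Z(B)=\langle Z(U),\sigma\rangle$.*

*Proof.* Consider the copies of the basis of $B'$ in $L\cap B^\perp$. Call two copies neighbors if they are orthogonal. By (4.2)(a), any two copies have a common neighbor. By (4.2)(b), $Z(U)$ is transitive on the neighbors of the given basis, and $\sigma$ carries that basis to one of its neighbors. So $\langle Z(U),\sigma\rangle$ is transitive on all the copies. It also contains the stabilizer $Z(U)$. ∎

(4.4) PROPOSITION. *$\Gamma$ is generated by $\Phi$ and the $\sigma_h$.*

*Proof.* Let $\Gamma'$ be the group they generate. By (4.3) it contains $Z(T_1)$ and $Z(T_2)$. Now $T_2=\langle\tau\rangle\perp\langle\nu_1\rangle$, and $Z(T_1)$ contains a reflection exchanging $\nu_1$ with a vector orthogonal to $T$. A second application of (4.3) gives $Z(\tau)\le\Gamma'$.

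Write $\langle\tau,\tau\rangle=-d$ and $b=d(c^2-1)$. The *neighbors* of $z\in\Gamma\tau$ are the vectors $cz+u$, where $u\in L\cap z^\perp$ has norm $b$. The group $Z(\tau)$ is transitive on the neighbors of $\tau$, and one of these is $\sigma_{h_0}\tau$. It therefore suffices to show that this graph on $\Gamma\tau$ is connected. Its edges have hyperbolic length $\ell=\operatorname{arccosh}c$.

Let $z\ne z'$ be vertices that are not neighbors. Write $z'=az+v$ with $v\perp z$, so that $a>1$ and $a\ne c$. A neighbor $cz+u$ of $z$ can be congruent to $\pm z'$ modulo a prime $q\nmid N$ only if $q$ divides $a^2-c^2$. By strong approximation we can choose $u$ so that no such congruence holds, and so that $u$ points almost in the direction of $v$.

Repeating this move, we either reach a neighbor of $z'$ or reduce to the case
$$\operatorname{dist}(z,z')<2\ell,\qquad z'\not\equiv\pm z\pmod q\quad\text{for all }q\nmid N.$$
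In that case $a<2c^2-1$, and $v$ is primitive at every $q\nmid N$.

The vector $cz+u$ is a common neighbor of $z$ and $z'$ if $u\in L$ has the form $u=cv/(a+1)+w$, where
$$w\perp z,\qquad w\perp v,\qquad\langle w,w\rangle=\frac{d\,(2c^2-1-a)}{a+1}>0.$$
Equivalently, $u\perp z$, $\langle u,v\rangle=cd(a-1)$ and $\langle u,u\rangle=b$.

At $q\nmid N$, primitivity gives an integral $u_1\perp z$ with the right product with $v$. The orthogonal complement of $z,v,u_1$ contains a hyperbolic plane over $\mathbb Z_q$, which we use to correct the norm. At the other places there is no obstruction. Strong approximation for $w$ now gives a common neighbor. ∎

## 5. A presentation in general position

(5.1) *Transverse relators.* Consider the graph with one vertex $0$, one vertex $[h]=\{h,\bar h\}$ for each pair, and an edge $h$ joining $0$ to $[h]$ for each $h\in\mathcal H$. Put the group $\Phi\times K$ at $0$, the group $K$ at each $[h]$, and trivial groups on the edges. Let $\mathfrak F$ be the fundamental group of this graph of groups, based at $0$. It is finitely generated.

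Up to conjugacy, an element of $\mathfrak F$ that crosses an edge is a word
$$W=t_{h_1}g_1\,t_{h_2}g_2\cdots t_{h_m}g_m.$$
Here $h_1,\dots,h_m$ is a closed edge path from $0$, and $g_i$ belongs to the group at the vertex reached after $i$ edges. Evaluating words in $\Gamma$ defines a homomorphism $\mathfrak F\to\Gamma$, which is onto by (4.4).

Suppose that $W$ has value $1$. Put $\gamma_i=t_{h_1}g_1\cdots t_{h_i}$. The $i$-th *block* of $W$ has subspace $\gamma_iV$ and limit set $\gamma_i\mathcal L(\Delta)$. We call it a *hub* if it lies over $0$, and a *connector* otherwise. By (3.1)(iii), the limit sets of blocks $i-1$ and $i$ meet exactly in $\gamma_i\mathcal L(M_{h_i})$.

Call the relator $W$ *transverse* if $m\ge4$ and, with indices read modulo $m$:

- $h_i\ne h_{i+1}$ for all $i$;
- distinct nonconsecutive blocks have disjoint limit sets.

(5.2) *Steps.* A *step* is a word $\varphi\, t_ht_{\bar h}\,\varphi'$ with $\varphi,\varphi'\in\Phi$. It leads from $\gamma\in\Gamma$ to $\gamma'=\gamma\varphi\sigma_h\varphi'$. These two elements are *adjacent over* $B=B_h$, in the sense that they agree on $B$ and $\gamma(V\ominus B)\perp\gamma'V$.

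Conversely, suppose that $\gamma,\gamma'$ are adjacent over $B$, and let $h$ be any index with $B_h=B$. Choose in $L$ any copy of the basis of $V\ominus(V_h+V_{\bar h})$ that is orthogonal to $\gamma V+\gamma'V$, and call its span $S$. Apply (4.2)(b) to $U_h+U_{\bar h}$, keeping $V$ fixed. This gives a step through $h$ and $\bar h$, from $\gamma$ to $\gamma'$, whose connector has subspace
$$\gamma V_h+\gamma'V_{\bar h}+S.$$

(5.3) PROPOSITION. *The kernel of $\mathfrak F\to\Gamma$ is normally generated by finitely many transverse relators.*

*Proof.* Since $\Gamma$ is finitely presented, it is enough to show that the set of all transverse relators normally generates the kernel.

*Copying a chain.* Let $\gamma_0,\dots,\gamma_l$ be a chain of successive steps. We may assume $l\ge3$, by inserting steps followed by their inverses. If the chain is closed, read indices modulo $l$.

Using (4.2), choose in turn elements $\gamma_i'\in\Gamma$ such that $\gamma_i'$ agrees with $\gamma_i$ on $T$, and $\gamma_i'E$ is orthogonal to $\gamma_jV$ for $|i-j|\le1$ and to $\gamma'_jE$ for $|i-j|=1$. Then $\gamma_i$ and $\gamma_i'$ are adjacent over $T$. Also $\gamma_i'$ and $\gamma_{i+1}'$ are adjacent over the same subspace as $\gamma_i$ and $\gamma_{i+1}$.

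By (5.2) we can choose steps from $\gamma_i$ to $\gamma_i'$, called *rungs*, and *copied steps* from $\gamma_i'$ to $\gamma'_{i+1}$. There are five pairs of each type. So we can give each rung a pair different from two prescribed ones. We can then give each copied step a pair different from those of the two rungs and the two copied steps that it meets.

Call the basis vectors of the spaces $\gamma_i'E$, and of the spaces $S$ for the rungs and copied steps, *new*. Each is chosen subject to fewer than $20k$ orthogonality conditions. By (4.2)(a), it may also be chosen outside any finite list of subspaces of dimension at most $4k$.

*The relators.* We use this construction in two ways.

(A) Given a closed chain, form the relator consisting of all the copied steps. Form also the squares consisting of one original step, two rungs and one copied step. The original closed word is a consequence of these.

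(B) Let $\beta$ be a word $\kappa$ at the vertex $0$, or a word $t_h\kappa t_{\bar h}$, with $\kappa\in K$. By (4.4) there is a chain from the value of $\beta$ to $1$. Form the relator consisting of $\beta$, the first rung, the copied chain, and the last rung reversed. If $\beta=\kappa$, give the two rungs different pairs. Otherwise give them pairs other than $[h]$.

Modulo the relators (B), every element of $\mathfrak F$ is a product of steps. Modulo the relators (A), a product of steps with value $1$ is trivial. So these relators normally generate the kernel, and they satisfy $h_i\ne h_{i+1}$.

*General position.* It remains to compare limit sets. Write the subspace of each block $X$ as a direct sum of an old part $O_X$ and a span of new vectors. The old parts are as follows.

- For a block of an original step, or of $\beta$, the old part is the whole subspace. Call these *base* blocks.
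- For the connector of a rung, it is the space $\gamma_iV_h$ shared with the base hub.
- For a copied hub or copied connector, it lies in the copy of $T$ belonging to that block. By (3.6) it contains no limit point of the block.

Choose each new vector outside every subspace spanned by two old parts and at most $2k$ earlier new vectors. Then the new vectors of any two blocks $X,X'$ are independent modulo $O_X+O_{X'}$.

Nonconsecutive blocks of one relator have no new vector in common. For two connectors at the same hub, this holds because the $E_h$ have disjoint bases. So the subspaces of nonconsecutive blocks meet in $O_X\cap O_{X'}$. This settles every pair that includes a copied block.

The base of a relator is empty, a single hub, or two hubs joined by a connector. In the last case, up to translation, the hubs have subspaces $V_h+U_h$ and $\kappa V_{\bar h}+U_{\bar h}$, with $\kappa\in K$. These meet only inside $V$. The limit sets of the two hubs meet $\partial V$ in $\mathcal L(M_h)$ and $\kappa\mathcal L(M_{\bar h})$, which are disjoint by (3.6).

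Finally, the limit points of a rung connector that lie in its old part form the set $\gamma_i\mathcal L(M_h)$, inside the limit set of its base hub. By the previous paragraph, this set misses the limit set of the other base hub, and hence that of a rung attached there. By (3.6), it misses the limit set of the other connector attached to the same hub. ∎

## 6. The group $\Lambda$

Fix relators as in (5.3). Let $I$ index all occurrences of letters $t_h$ in them, and let $i+1$ denote the cyclic successor of $i$. The element $g_i$ lies at a vertex $v(i)$ common to the edges $h_i\ne h_{i+1}$.

Put $\Gamma_0=\Phi\times\Delta$ and $\Gamma_{[h]}=\Delta$. Let $\pi:\Gamma_v\to\Delta$ be the projection, and write $\psi$ also for $\psi\circ\pi$. Thus $\psi(g_i)=1$.

Give $\Delta$ a word metric, and let $\Omega$ be the ball of radius $R$. The construction works for every $R$. We shall specify $R$ in (7.1).

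(6.1) *Choices.* Let $\omega\in\Omega$, $x\in M_h$ and $y\in M_{h'}$, and consider the equation $\psi(x\omega y)=1$. By (3.1)(i), if $h\ne h'$ it has at most one solution $(x,y)$. If $h=h'$, it determines $yx$. Let $R'$ bound the lengths of $x$ and $y$ in all the solutions with $h\ne h'$.

Choose a finite index normal subgroup $\Delta'\lhd\Delta$ containing no nontrivial element of the finite set formed by
$$x\omega y\,\pi(g_i)^{-1}\quad(h\ne h',\ i\in I)\qquad\text{and}\qquad\omega yx\quad(h=h').\tag{1}$$
Here $(x,\omega,y)$ runs over the solutions. Put $K'=K\cap\Delta'$.

In each $M_h$ choose free generators $a,b$ of a subgroup $M_h'$ of rank two. Let $D_h$ be generated by
$$a^{j}\,b\,a^{-j}\quad\text{and}\quad a^{2j+1}\,b\,a^{-2j}\qquad(j=3!,\,4!,\,5!,\dots).$$
These elements form a free basis. The subgroup $D_h$ is dense in $\hat M'_h$, since in any finite quotient two of its generators become $b$ and $ab$.

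In the Schreier graph of $D_h$ in $M_h'$, the negative powers of $a$ lie in a hanging tree. So we can choose negative powers $f_i\in M'_{h_i}$ $(i\in I)$, far apart, with the following property.

(2) Suppose $h_i=h_{i'}=h$ and $d\in D_h$. Unless $i=i'$ and $d=1$, the element $f_i^{-1}df_{i'}$ has length greater than $2R'+R$, and its image under $\psi$ is not a syllable of an element of $\psi(\Omega)\cap F$.

Syllables refer to the free product decomposition that defines $F$. Choose $e>0$ so that no $w_h^{\pm e}$ is such a syllable, and choose $u_h\in\Delta$ with $\psi(u_h)=w_h^e$. Put
$$\tilde D_h=u_hD_hu_h^{-1},\qquad \tilde t_h=u_ht_hu_h^{-1},\qquad c_i=u_{h_i}f_i\,g_i\,f_{i+1}^{-1}u_{h_{i+1}}^{-1}\in\Gamma_{v(i)}.$$
The involution $\tilde t_h$ commutes with $\tilde D_h$. Since $t_h$ commutes with $M_h$, each of our relators gives
$$\tilde t_{h_1}c_1\,\tilde t_{h_2}c_2\cdots\tilde t_{h_m}c_m=1.\tag{3}$$

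For a vertex $v$, let $C_v\le F$ be generated by the groups $\psi(\tilde D_h)$, for the edges $h$ at $v$, and by the elements $\psi(c_i)$ with $v(i)=v$.

(6.2) LEMMA. *$C_v$ is the free product of these groups and of the infinite cyclic groups $\langle\psi(c_i)\rangle$. Suppose that an element of $C_v$ lies in $\psi(u_hM_h\,\Omega\,M_{h'}u_{h'}^{-1})$. Then either $h=h'$ and it lies in $\psi(\tilde D_h)$, or it lies in $\psi(\tilde D_h\,c_i^{\pm1}\tilde D_{h'})$, where $c_i^{\pm1}$ begins with $u_h$ and ends with $u_{h'}^{-1}$.*

*Proof.* Take a reduced word in the stated factors, and cancel adjacent pairs $w_h^{-e}w_h^{e}$. What remains is a product of runs
$$w_h^{e}\,x_0x_1\cdots x_r\,w_{h'}^{-e},$$
where $r$ is the number of letters $\psi(c_i)^{\pm1}$ in the run.

If $r=0$, then $x_0$ is a nontrivial element of $\psi(D_h)$. Otherwise $x_0$ and $x_r^{-1}$ have the form $\psi(df_i)\ne1$, and the other $x_j$ are images of elements covered by (6.1)(2). Consecutive $x_j$ lie in different free factors, because $h_i\ne h_{i+1}$. So this is a normal form in $F$, and the first assertion follows.

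Now consider an element of $F$ that lies in $\psi(M_h\Omega M_{h'})$. All its syllables, except possibly a first and a last one in $\psi(M_h)$ and $\psi(M_{h'})$, are syllables of an element of $\psi(\Omega)\cap F$. By the choice of $e$, the word is therefore a single run from $h$ to $h'$, or it is empty and $h=h'$. By (6.1)(2) we have $r\le1$. ∎

(6.3) *The vertex groups.* Put $\Psi_v=\Gamma_v/\Delta'$, and let $\chi:\Gamma_v\to\Psi_v$ be the quotient map. The group $\Psi_v$ is finitely presented. Since $\psi(\Delta')=Q$, the map $(\chi,\psi)$ identifies $\Gamma_v/K'$ with $\Psi_v\times Q$.

By (6.2) there is a homomorphism $\theta:C_v\to\Psi_v$ with $\theta\psi=\chi$ on the groups $\tilde D_h$ and the elements $c_i$. It is recursive on the evident free basis. Apply (2.4), with the finite set $\psi(\Omega)$, to obtain $P_v\le Q$ and an extension $\theta:P_v\to\Psi_v$. Define
$$\Lambda_v=\{\gamma\in\Gamma_v\ :\ \psi(\gamma)\in P_v,\ \ \chi(\gamma)=\theta\psi(\gamma)\}.$$
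This group contains the $\tilde D_h$ and $c_i$ belonging to $v$.

(6.4) PROPOSITION. (a) *$\Lambda_v$ is finitely generated, and $\hat\Lambda_v\to\hat\Gamma_v$ is an isomorphism. The projection $\pi$ is injective on $\Lambda_v$, with image of infinite index in $\Delta$.*

(b) *Let $h,h'$ be edges at $v$, and let $\mu\in\Lambda_v$, $x\in M_h$, $y\in M_{h'}$. Suppose that $u_hx$ and $\pi(\mu)u_{h'}y$ are at distance at most $R$ in $\Delta$. Then either $h=h'$ and $\mu\in\tilde D_h$, or else the following holds, possibly after exchanging the roles of the two points. For some $i$ with $v(i)=v$ and $(h,h')=(h_i,h_{i+1})$, and some $d\in D_h$, $d'\in D_{h'}$, we have*
$$\mu=\tilde d\,c_i\,\tilde d',\qquad \operatorname{dist}(x,df_i)\le R',\qquad\operatorname{dist}(y,d'^{-1}f_{i+1})\le R'.$$
*Here $\tilde d$ and $\tilde d'$ are the corresponding elements of $\tilde D_h$ and $\tilde D_{h'}$.*

*Proof.* (a) There is an exact sequence $1\to K'\to\Lambda_v\to P_v\to1$, so $\Lambda_v$ is finitely generated. The exact sequence
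$$\hat K'\to\hat\Lambda_v\to\hat P_v\to1$$
maps to the exact sequence
$$1\to\hat\Delta'\to\hat\Gamma_v\to\hat\Psi_v\to1.$$
The outer maps are isomorphisms, by (2.2) and (2.4). Hence so is the middle one.

If $\gamma\in\Lambda_v$ and $\pi(\gamma)=1$, then $\psi(\gamma)=1$. So $\gamma\in K'$, and therefore $\gamma=1$. Finally $P_v\cap F=C_v\ne F$, so $P_v$ is a proper subgroup of $Q$. It has infinite index since $\hat Q=1$.

(b) Write $\pi(\mu)=u_h\,x\omega y^{-1}u_{h'}^{-1}$ with $\omega\in\Omega$. Then $\psi(\mu)\in P_v\cap F\psi(\omega)F\subset C_v$, so (6.2) applies. The kernel of $\psi$ on $\Lambda_v$ is $K'$, which is normal in $\Gamma_v$.

In the first case of (6.2), we have $h=h'$ and $\mu=\kappa\tilde d$ with $\kappa\in K'$. Then $x\omega y^{-1}d^{-1}$ is a conjugate of $\kappa$ in $\Delta$. It is also conjugate to an element of the second kind in (6.1)(1). So $\kappa=1$.

In the second case we may suppose that $\mu=\kappa\,\tilde dc_i\tilde d'$ with $\kappa\in K'$. Put $x'=f_i^{-1}d^{-1}x$ and $y'=y^{-1}d'^{-1}f_{i+1}$. Then $x'\omega y'\pi(g_i)^{-1}$ is a conjugate of $\kappa$. In particular $\psi(x'\omega y')=1$. So $x'$ and $y'$ have length at most $R'$, and $\kappa=1$ by the choice of $\Delta'$. ∎

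(6.5) *Definition.* Let $\Lambda\le\Gamma$ be generated by $\Lambda_0$, the groups $\tilde t_h\Lambda_{[h]}\tilde t_h$, and the elements $\tilde t_h\tilde t_{\bar h}$. It is finitely generated. It consists of the products along closed edge paths from $0$, formed with edge letters $\tilde t_h$ and vertex groups $\Lambda_v$.

(6.6) PROPOSITION. *$\hat\Lambda\to\hat\Gamma$ is an isomorphism.*

*Proof.* By (6.4)(a), the closure of $\Lambda$ in $\hat\Gamma$ contains $\Gamma_0$ and the groups $\tilde t_h\Delta\tilde t_h$. It therefore contains the $u_h$, the groups $t_h\Delta t_h$, and finally the $\sigma_h$. By (4.4) it is all of $\hat\Gamma$.

It remains to extend to $\Gamma$ a homomorphism $\alpha$ from $\Lambda$ to a finite group. Choose one edge $h$ in each pair. By (6.4)(a), the restriction $\alpha|\Lambda_0$ extends to a homomorphism $\alpha_0$ on $\Gamma_0$. Likewise $\mu\mapsto\alpha(\tilde t_h\mu\tilde t_h)$ extends from $\Lambda_{[h]}$ to a homomorphism $\alpha_{[h]}$ on $\Delta$.

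Put $p_h=1$ and $p_{\bar h}=\alpha(\tilde t_{\bar h}\tilde t_h)$. Then $\alpha$ is computed on a closed path product by using $\alpha_v$ at the vertex $v$, and using $p_h$ or $p_h^{-1}$ as an edge $h$ is crossed away from or toward $0$. For every $h\in\mathcal H$ put
$$q_h=\alpha_0(u_h)^{-1}\,p_h\,\alpha_{[h]}(u_h).$$
Since $\tilde t_h$ commutes with $\tilde D_h$, we have
$$\alpha_0(f)=q_h\,\alpha_{[h]}(f)\,q_h^{-1}\tag{4}$$
for $f\in D_h$. By density, (4) holds for all $f\in M'_h$, and in particular for the $f_i$.

Define a homomorphism $\beta$ on $\mathfrak F$ by using $\alpha_v$ at the vertices and $q_h^{\pm1}$ on the edges. Apply $\alpha$ to (6.1)(3), and use (4) to cancel the $f_i$. This shows that $\beta$ kills each of our relators. By (5.3), $\beta$ is a homomorphism on $\Gamma$.

By (2.2), $K$ is dense in $\hat\Delta$. Hence $\beta=\alpha_0$ on all of $\Gamma_0$, and
$$\beta(t_hxt_h)=q_h\,\alpha_{[h]}(x)\,q_h^{-1}\qquad(x\in\Delta).$$
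Also $\beta(\sigma_h)=q_hq_{\bar h}^{-1}$. Substituting these formulas gives
$$\beta(\tilde t_h\mu\tilde t_h)=p_h\,\alpha_{[h]}(\mu)\,p_h^{-1},\qquad\beta(\tilde t_h\tilde t_{\bar h})=p_hp_{\bar h}^{-1}.$$
So $\beta$ agrees with $\alpha$ on the generators of $\Lambda$. ∎

## 7. Discreteness

(7.1) *Local models.* Let $W$ be one of our transverse relators, with $\gamma_i$ as in (5.1). Form a graph $Z_W$ from $m$ copies of the Cayley graph of $\Delta$, with vertices $(i,x)$ for $i\in\mathbb Z/m$. Add the edges
$$\big(i-1,\ \pi(g_{i-1})x\big)\ \text{—}\ (i,x)\qquad(x\in M_{h_i}).$$
Map $Z_W$ to $\mathbb H^n$ by $(i,x)\mapsto\gamma_ix\,o$. This map is Lipschitz, since $\Phi$ fixes $o$ and $t_h$ commutes with $M_h$.

We claim that it is a quasi-isometric embedding. On a single block this is the convex cocompactness of $\Delta$.

Two nonconsecutive blocks have disjoint limit sets. So Gromov products at $o$ between their points are bounded. The hyperbolic distance between two such points is then, up to a constant, the sum of their distances from $o$. This gives the required lower bound.

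For consecutive blocks, translate so that their images are $\Delta o$ and $t_h\Delta o$. Translating further by $M_h$, we may suppose that the first point is $xo$ with $x$ shortest in $M_hx$. Such points accumulate only on $\mathcal L(\Delta)\setminus\mathcal L(M_h)$, which is disjoint from $t_h\mathcal L(\Delta)$. The Gromov products are again bounded, and the claim follows.

The last argument also applies to the graph $Z_h$ made of just two blocks joined along $M_h$. There are finitely many graphs $Z_W$ and $Z_h$, and none of them depends on the choices made in Section 6. *Choose $R$ so that the local-to-global principle applies to their quasi-isometry constants.*

(7.2) *The graph $Z$.* Put $\Lambda(0)=\Lambda$ and $\Lambda([h])=\Lambda\tilde t_h=\Lambda\tilde t_{\bar h}$. The vertices of $Z$ over $v$ are the classes $[\lambda,x]_v$, with $\lambda\in\Lambda(v)$ and $x\in\Delta$, subject to
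$$[\lambda\mu,x]_v=[\lambda,\pi(\mu)x]_v\qquad(\mu\in\Lambda_v).$$
For fixed $\lambda$ and $v$ they span a *block*, which is a copy of the Cayley graph of $\Delta$.

If $h$ joins $v$ to $v'$ and $\lambda\in\Lambda(v)$, we add the edges
$$[\lambda,u_hx]_v\ \text{—}\ [\lambda\tilde t_h,u_hx]_{v'}\qquad(x\in M_h).$$
Call this family of edges a *seam*, and call $x$ the coordinate along it. The seam depends only on $h$ and the coset $\lambda\tilde D_h$. It is the same seam when described from $v'$, using $\lambda\tilde t_h$.

The graph $Z$ is connected. By (6.4)(a), $\Lambda$ acts freely on its vertices, with infinitely many orbits. The map
$$\zeta:Z\to\mathbb H^n,\qquad[\lambda,x]_v\mapsto\lambda x\,o,$$
is well defined, equivariant and Lipschitz.

For a relator $W$, put
$$\tilde\gamma_i=\tilde t_{h_1}c_1\cdots\tilde t_{h_i}=u_{h_1}f_1\,\gamma_i\,f_i^{-1}u_{h_i}^{-1}.$$
For each $\lambda\in\Lambda$, the formula
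$$(i,x)\mapsto[\lambda\tilde\gamma_i,\ u_{h_i}f_ix]$$
defines a graph morphism $Z_W\to Z$; it closes up by (6.1)(3). We call it a *copy* of $W$. Its composite with $\zeta$ is the model map of (7.1), followed by the isometry $\lambda u_{h_1}f_1$. In the same way, each seam together with its two blocks is the image of some $Z_h$.

On the $i$-th seam of a copy, call the image of the edge with $x=1$ a *station*. On any seam of kind $h$, the stations have the coordinates $df_i$, with $d\in D_h$ and $h_i=h$. By (6.1)(2), they are more than $2R'+R$ apart, and each belongs to exactly one copy and one index $i$.

In this language, (6.4)(b) says:

(∗) If two distinct seams meet one block at points at most $R$ apart, then they are consecutive seams of a copy. Each of the two points is within $R'$ of the station of that copy on its seam.

In particular, each vertex of $Z$ lies on at most two seams. So $Z$ has bounded valence.

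(7.3) PROPOSITION. *$\zeta$ is a quasi-isometric embedding. The group $\Lambda$ is discrete and has infinite covolume.*

*Proof.* Consider a geodesic in $Z$ of length at most $R$. If it crosses at most one seam, possibly several times, it lifts to some $Z_h$.

Otherwise, by (∗), each passage from one seam to a different one takes place in a copy, near its stations. Two successive passages have a seam in common. The two stations that they determine on this seam are at most $2R'+R$ apart, so they coincide. All the passages therefore belong to one copy, and the geodesic lifts to $Z_W$.

In either case the lift is a geodesic, because a graph morphism does not increase distances. Its image in $\mathbb H^n$ is therefore a quasigeodesic with the constants of (7.1). By the choice of $R$, the map $\zeta$ takes all geodesics to uniform quasigeodesics. So it is a quasi-isometric embedding. Since $\Lambda$ acts freely on the vertices of the locally finite graph $Z$, it is discrete.

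Suppose that $\Lambda$ were a lattice. The number of elements of $\Lambda$ that move a point $\zeta(z)$ by at most $1$ is bounded independently of the vertex $z$. So these points avoid the deep parts of the cusps, and they project to a bounded subset of $\Lambda\backslash\mathbb H^n$. Since $\zeta$ is a quasi-isometric embedding and $Z$ has bounded valence, $\Lambda\backslash Z$ would then be finite. It is not. ∎

## 8. Proof of Theorem 1.2

Let $N$, $n_0$ and $\Gamma$ be as in (4.1), and let $\Lambda$ be as in (6.5), with $R$ chosen as in (7.1). Part (b) is (6.6).

By (2.1), every representation of $\Lambda$ extends uniquely to $\Gamma$. The group $\Gamma$ is an irreducible $S$-arithmetic lattice of higher rank in
$$\mathrm O(n,1)\times\prod_{q\mid N}\mathrm O(n,1;\mathbb Q_q).$$
By Margulis [Mar], it is representation rigid, reductive and superrigid, and its finite index subgroups have finite abelianization. These properties pass to $\Lambda$ by (b) and (2.1). This proves (c).

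By (2.1), a line fixed by $\Lambda$ in an algebraic representation of $\mathrm O(n,1)$ is also fixed by $\Gamma$. By Chevalley's theorem, the two groups have the same Zariski closure. Together with (7.3), this proves (a).

For (d), suppose that $\Lambda$ is of arithmetic type. A finite index subgroup of $\Lambda$ is Zariski dense in a simple group, up to finite index. So it has no infinite solvable normal subgroup, and no two commuting infinite normal subgroups. Some finite index subgroup $\Lambda_1$ is therefore isomorphic to an irreducible $S$-arithmetic lattice in a product $H$ of noncompact adjoint simple groups over local fields of characteristic zero.

If $H$ has rank at least two, Margulis superrigidity extends the given embedding of $\Lambda_1$, on a subgroup of finite index, to a continuous homomorphism from $H$. This homomorphism factors through a simple factor of rank one. The lattice projects densely to that factor, which contradicts the discreteness of $\Lambda$.

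If $H$ has rank one, then by (b) and (2.1) the embedding $\Lambda_1\to H$ extends to a finite index subgroup of $\Gamma$. By superrigidity, it comes from one of the factors in which $\Gamma$ is a lattice. The $q$-adic factors have higher rank. So $H$ is locally isomorphic to $\mathrm O(n,1)$, and $\Lambda_1$ is a lattice in its given embedding. This contradicts (a), and proves (d). ∎
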